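\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[Ferromagnetism of the continuum Fermi gas]{A ferromagnetic phase of the continuum Fermi gas with spin-independent repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D Fermi gas in the continuum, with no external field and with a spin-independent, non-negative pair potential. We construct such a potential, a hard core followed by an integrable tail, for which the gas is unpolarized in the dilute limit while, for an interval of larger chemical potentials, every ground state in a large periodic box is fully polarized. Thus a ferromagnetic transition, as suggested by the Huang--Yang formula, does occur for some interaction. The particles form a crystal by themselves. We prove that this crystal has no defects at all, and that the permutations its particles can perform are exactly the even ones. The potential is anisotropic and is designed for the purpose; hard spheres are not covered.
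\end{abstract}
\maketitle

\section{Introduction}

The 1957 expansion of Huang and Yang \cite{HY}, written for unequal spin densities, gives the ground state energy density of a dilute spin-$1/2$ Fermi gas with scattering length $\mathfrak a_0$ as
\begin{equation}\label{HY}
e(\rho_\uparrow,\rho_\downarrow)=\frac35(6\pi^2)^{\frac23}\big(\rho_\uparrow^{\frac53}+\rho_\downarrow^{\frac53}\big)+8\pi\mathfrak a_0\rho_\uparrow\rho_\downarrow+O(\rho^{\frac73}).
\end{equation}
The first term prefers equal densities and the second prefers polarization. Taken at face value, they predict that the gas turns ferromagnetic at $k_F\mathfrak a_0=\pi/2$ \cite{Huang}. This is Stoner's transition \cite{Stoner}, and it is one of the main physical uses of \eqref{HY}.

The expansion is now well understood. Its first two terms were proved by Lieb, Seiringer and Solovej \cite{LSS}, and extended to positive temperature by Seiringer \cite{Sei}. The term of order $\rho^{7/3}$ was obtained by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS}, and by Chen, Wu and Zhang \cite{CWZ}, who also treat the pressure at low temperature. These theorems concern the dilute limit, where the kinetic term wins, so they cannot tell whether the transition exists. For hard spheres the question has been studied numerically \cite{PBGT,CRT,AMBP}.

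Rigorous results on ferromagnetism from spin-independent forces are scarce. In one dimension it is impossible \cite{LM,AL}. The known examples are lattice models, such as the Hubbard model with one hole \cite{Nagaoka} or with flat bands \cite{Mielke,Tasaki92}; see \cite{Lieb,Tasaki}. The closest to our work is the observation of Thouless \cite{Thouless} that fermions which can be exchanged only by even permutations are ferromagnetic. It has been made into theorems for lattice models with restricted hopping \cite{AL,BSL,KE}, where the lattice and the allowed moves are given in advance. To our knowledge, ferromagnetism has not been proved for any translation-invariant Schr\"odinger operator with a spin-independent pair potential in the thermodynamic limit. This paper gives an example.

\subsection{The Model}
Let $\Lambda_L=\R^3/L\Z^3$. A \emph{repulsive potential} is an even function $v$ that equals $+\infty$ on a compact neighbourhood $K$ of the origin, and elsewhere equals a non-negative, bounded, continuous and integrable function $v_{\rm t}$, the tail. We periodize $v$ on $\Lambda_L$, and we identify a configuration $X\in\Lambda_L^N$ with its periodic extension to $\R^3$ when convenient. The Hamiltonian for $N$ fermions with $\mathbf q\ge2$ spin states is
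\begin{equation}\label{HN}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{1\le i<j\le N}v(x_i-x_j).
\end{equation}
Its form domain consists of the antisymmetric elements of $H^1_0(\mathcal A_N;(\mathbb C^{\mathbf q})^{\otimes N})$, where
\[
\mathcal A_N=\{X\in\Lambda_L^N:\ x_i-x_j\notin K+L\Z^3\text{ for all }i\ne j\}
\]
is the open set of \emph{allowed} configurations. It is empty for large $N$. A \emph{ground state} at chemical potential $\mu$ is a minimizer of $\langle\Psi,(H_N-\mu N)\Psi\rangle$ over all $N$ and all normalized $\Psi$. We call $\Psi$ \emph{fully polarized} if it takes values in the symmetric tensors. For $\mathbf q=2$ this means that the total spin is $S=N/2$.

\subsection{Main Theorem}

\begin{theorem}[Ferromagnetic transition]\label{core}
There are a repulsive potential $v$, an integer $M$ and numbers $0<\mu_1<\mu_2$ with the following properties.
\begin{enumerate}
\item Let $\mathbf q\ge2$. For all sufficiently large $L\in M\mathbb N$ and all $\mu\in[\mu_1,\mu_2]$, every ground state has $N\ge L^3/2$ particles and is fully polarized.
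\item Let $\mathbf q=2$. With the maximum taken over ground states of definite total spin $S$,
\[
\lim_{\mu\downarrow0}\ \limsup_{L\to\infty}\ \max\frac SN=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $\mathbf q=2$, part (1) gives the largest possible spin correlation at all distances. In a Zeeman field $h$, it shows that the zero temperature pressure satisfies $P(\mu,h)=P(\mu+|h|,0)$ whenever $\mu+|h|\in[\mu_1,\mu_2]$. So the pressure has a corner at $h=0$, and the spontaneous magnetization is saturated.
\end{remark}

\begin{remark}
The complement of $K$ is connected, so the hard core does not tie particles together, and $v(x)=o(|x|^{-3})$ at infinity. The ferromagnetic phase is a solid. It has periodic long-range order, see \eqref{LRO}, and it contains no vacancies or other defects, not even as zero-point fluctuations.
\end{remark}

\begin{remark}
The theorem is an existence result at zero temperature. The potential is neither radial nor compactly supported. We do not decide whether hard spheres, or any fluid phase, can be ferromagnetic.
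\end{remark}

\subsection{Outline of the Proof \& Absence of Defects}
Full polarization is an exact statement. A spin wave of long wavelength costs arbitrarily little energy per volume, so no asymptotic formula for the energy can imply it. To apply the idea of Thouless we must exclude odd permutations completely, and already a pair of vacancies may permit them. The proof has three parts.

First, we design the hard core around a periodic set $P$. It allows small vibrations of $P$ and the cyclic rotation of certain triples. We show that a perfect crystal can do nothing else, so that it performs only even permutations.

Second, we use the tail to prove \emph{local order}: if the ground state is modified at a bounded cost in total energy, then it is still likely to be a perfect crystal near any given point. The tail is a sum of Kac potentials on widely separated scales with slowly decreasing strengths. Each scale is dominated by the larger ones together, so order passes from the scale of the box down to the unit scale. The treatment of a single scale follows \cite{LP,Lieb66}, with a kernel that is a convolution square as in \cite{LMP}. Long-range tails have been used to produce order or phase transitions in other settings \cite{Israel,Suto,OAI}.

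Third, we turn ``likely'' into ``always''. Since a perfect crystal cannot create a defect, conditioning the ground state on a defect near a suitable point costs a bounded energy, however rare the defects are. This contradicts local order. The same argument shows that all even permutations do occur.

Section \ref{pot} constructs $v$, and Section \ref{tools} collects tools. Section \ref{props} states three propositions, from which Theorem \ref{core} is deduced in Section \ref{main}. They are proved in Sections \ref{rig}--\ref{loc}.

\section{Construction of the Potential}\label{pot}

\subsection{Sites and Rings}
Put $R_0=10^3$ and $M=10^5$. For $z\in\Z^3$ choose a \emph{site} $p_z$ with $|p_z-z|<10^{-3}$, and let $P=\{p_z\}$. A \emph{ring} is a triple $T=(p_z,p_{z+e_1},p_{z+e_k})$ with $k\in\{2,3\}$. It has three \emph{legs}, each going from one of its sites to the next in cyclic order. We write $T(a)$ for the ring of a leg $a$. For each leg choose an \emph{apex} $\xi_a$ within $10^{-3}$ of its midpoint. All choices are $M\Z^3$-periodic. Let $\gamma_a:[0,1]\to\R^3$ be the piecewise affine path that visits the start of $a$, the apex and the end of $a$ at times $0,\frac12,1$.

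Let $\Gamma$ be the union of the following curves, of which there are finitely many by periodicity:
\begin{itemize}
\item[(I)] $s\mapsto\pm(\gamma_a(s)-p)$, where $p\in P\setminus T(a)$ and $\dist(p,T(a))\le R_0+10$;
\item[(II)] $s\mapsto\gamma_a(s)-\gamma_b(s)$, where $a\ne b$ are legs of the same ring.
\end{itemize}
These are the relative positions that occur when one ring rotates and all other particles rest. The set $\Gamma$ contains every $p-p'$ with $0<|p-p'|\le R_0+5$. An elementary computation gives $\dist(0,\Gamma)>0.43$.

Take the real vector space with one basis vector $[y]$ for each site or apex $y$ modulo $M\Z^3$. Every linear combination of sites and apexes has a \emph{symbol} in this space. We choose the sites and apexes outside a null set, so that the following hold.
\begin{itemize}
\item[(G1)] An integer combination of sites lies in $M\Z^3$ only if its symbol is zero.
\item[(G2)] A real linear relation among three integer combinations of the sites and apexes in a ball of radius $M/4$ holds only if it holds for their symbols.
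\item[(G3)] Two points on the curves (I), (II) coincide only if their symbols do.
\end{itemize}
Conditions (G1) and (G2) exclude countably many proper algebraic sets. In (G3), a coincidence with different symbols imposes three independent linear equations, while the two curves supply only two parameters.

A \emph{frame} is a set $F=\theta\pm P$ with $\theta\in\R^3$. Let $\mathcal D_p$ be the union of the rays $\{\lambda(\xi_a-p):\lambda\ge0\}$ over the legs $a$ that start or end at $p$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item Near an interior point of one of the curves, $\Gamma$ coincides with that curve.
\item Let $0<|p-p'|\le R_0$. Near the origin, $\Gamma-(p-p')$ is the union of the rays in the following directions, where $a$ has an endpoint at $p$ and $b$ has an endpoint at $p'$:
\begin{itemize}
\item $\xi_a-p$, if $p'\notin T(a)$;
\item $-(\xi_b-p')$, if $p\notin T(b)$;
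\item $(\xi_a-p)-(\xi_b-p')$, if $T(a)=T(b)$ and the two legs both start, or both end, at these sites.
\end{itemize}
\item A set whose differences all lie in $P-P$ is contained in a frame. Three points of a frame that are distinct modulo $M\Z^3$ determine it.
\end{enumerate}
\end{lemma}

\begin{proof}
The symbol of an interior point of a curve determines the curve and the parameter. The symbol of an endpoint $p-p'$ determines the pair of sites up to a period. So (G3) gives (1) and (2).

For (3), work modulo $M\Z^3$ and fix a point $y_0$ of the set. By (G1), every other point is uniquely of the form $y_0+p-p'$, and any two of them share either $p$ or $p'$. Hence all of them share $p$, or all of them share $p'$. Two such points already decide between these cases.
\end{proof}

\subsection{The Hard Core}
For a small $\varepsilon\in(0,10^{-2})$ let
\begin{equation}\label{K}
K=\{x:\ |x|\le R_0,\ \dist(x,\Gamma)\ge\varepsilon\}.
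\end{equation}
Then $K=-K$, and $K$ contains the closed ball of radius $0.4$. Its complement is connected, because any site $p$ can be joined to infinity along rings that avoid a given site $p'\neq p$.

An \emph{ideal configuration} is obtained as follows. Choose a family of rings at mutual distance at least $20$, and for each a parameter $s_T\in[0,1]$. Replace the sites of $T$ by the three points $\gamma_a(s_T)$. Then apply a map $x\mapsto\theta\pm x$, which defines the frame of the configuration. A ring is \emph{active} if $0<s_T<1$. The ideal configurations form a compact set under local convergence. We measure the distance from them by
\begin{equation}\label{Delta}
\Delta_x(X)=\min_{Y\text{ ideal}}\ \sup_{|y-x|\le100}\big|\min\{\dist(y,X),1\}-\min\{\dist(y,Y),1\}\big| .
\end{equation}
This function is $1$-Lipschitz in $X$. If $X$ is allowed and $\Delta_x(X)<0.1$, then the particles in $B(x,99)$ are matched one-to-one with the points of $Y$ nearby, with error at most $\Delta_x(X)$.

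\subsection{The Tail}
Let $\mathbb T=\R^3/M\Z^3$ and $D=P-P$. Choose $c<10^{-2}$ such that distinct points of $D$ are at least $10c$ apart, and set
\[
w(x)=\min\{\dist(x,D),c\}^2 .
\]
This is an even Lipschitz function on $\mathbb T$ with $w(0)=0$. Fix an even function $0\le\varphi\in C_c^\infty(B(0,\frac12))$ of integral one. For $n\ge1$ let
\begin{equation}\label{levels}
\varphi_n=R_n^{-3}\varphi(\cdot/R_n),\quad J_n=\varphi_n*\varphi_n,\quad f_n=A(1-\kappa)^{n-1},\quad\eta_n=\kappa f_n .
\end{equation}
Thus $f_n=\sum_{k\ge n}\eta_k$. The tail is
\begin{equation}\label{tail}
v_{\rm t}=w\sum_{n\ge1}\eta_nJ_n,
\end{equation}
and we call its $n$-th term \emph{level} $n$. We take $\mu_1=mA$ and $\mu_2=2mA$. Let $n_0$ be the least integer with $f_{n_0+1}\le A/2$. Then $f_{n_0+1}\ge A/4$.

The parameters are chosen in the following order.
\begin{enumerate}
\item The numbers $\delta_1$ and $\varepsilon$ come from Proposition \ref{rigprop}. We put $\delta_2=\min\{\delta_1,\varepsilon\}/10$ and $C_0=10^8\delta_1^{-2}$.
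\item Each of $m,\delta,\kappa,\beta,A^{-1}$ is sufficiently small in terms of the preceding parameters.
\item Each of $\ell_0,L_0,R_1,\ell_1,L_1,R_2,\dots\in M\mathbb N$ is sufficiently large in terms of the preceding parameters.
\end{enumerate}
Constants $C$ depend only on the sites, the apexes, $\varphi$ and the choices in (1). All estimates are uniform in $\mu\in[\mu_1,\mu_2]$. We often use that an allowed configuration has at most $C$ particles in a unit cube. In particular, level $n$ contributes at most $C\eta_n$ to the energy of any one particle.

\section{The Scalar Problem and Periodized Densities}\label{tools}

\subsection{The Scalar Problem}
From now on, $H$ denotes the operator $H_N-\mu N$ acting on scalar functions in $H_0^1(\mathcal A_N)$, with \emph{no} symmetry condition and with $N$ arbitrary. Let $E$ be its lowest eigenvalue over all $N$. A \emph{ground component} is a connected component $\mathcal C$ of some $\mathcal A_N$ on which $E$ is attained. It carries a unique normalized ground state $\Psi_0>0$. For Lipschitz $f$,
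\begin{equation}\label{dirichlet}
\langle f\Psi_0,(H-E)f\Psi_0\rangle=\int|\nabla f|^2\Psi_0^2 .
\end{equation}
A \emph{weight} is a real Lipschitz function $f$ with $\int f^2\Psi_0^2=1$ and $\int|\nabla f|^2\Psi_0^2\le C_0$. We write $\mathbb P_f=f^2\Psi_0^2\,dX$. For Lipschitz $0\le g\le1$, \eqref{dirichlet} gives
\begin{equation}\label{cut}
\langle gf\Psi_0,(H-E)gf\Psi_0\rangle\le2C_0+2\|\nabla g\|_{L^\infty(\mathcal C)}^2 .
\end{equation}

\begin{lemma}\label{prob}
Let $G$ be a Lipschitz function with $|\nabla G|\le b$ on $\mathcal C$, and suppose that $H-E\ge\lambda G$ with $\lambda>0$. Then for every weight $f$ and every $t>0$,
\[
\mathbb P_f(G\ge2t)\le\frac{2(C_0+b^2t^{-2})}{\lambda t}.
\]
\end{lemma}
\begin{proof}
Use \eqref{cut} with $g=\min\{1,(G/t-1)_+\}$.
\end{proof}

We will \emph{localize} as follows. Let $\sum_\alpha\chi_\alpha^2=1$ be a one-particle partition of unity with bounded overlap and bounded gradients. Decompose a state $\Psi$ into the pieces $\Psi\prod_i\chi_{\alpha_i}(x_i)$. This assigns each particle to a region and leaves the distribution of the positions unchanged. By the IMS formula, the energy changes by at most $C$ times the volume on which some $\chi_\alpha$ varies. The marginal of any group of particles is again a mixed state obeying the hard core. Since $v\ge0$, for a lower bound we may drop any interaction, and we may discard particles at the cost $\mu$ each.

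\subsection{Periodized Densities}
For non-negative measures on $\mathbb T$, let $|\nu|$ be the mass and put
\[
W(\nu,\nu')=\iint w(x-y)\,d\nu(x)\,d\nu'(y),\qquad W(\nu)=W(\nu,\nu).
\]
For a frame $F$, let $\nu_F$ be the uniform probability measure on its $M^3$ points in $\mathbb T$. By Lemma \ref{generic}(3), the function $w*\nu_F$ vanishes exactly on $F$. We call $\nu$ \emph{$\alpha$-admissible} if every open ball of radius $1/5$ has mass at most $(1+\alpha)M^{-3}$.

\begin{lemma}\label{measures}
For every $\alpha'>0$ there is $\alpha>0$ such that the following holds. If $\nu$ is $\alpha$-admissible, $W(\nu)\le\alpha$ and $|\nu|\ge1-\alpha$, then some frame $F$ satisfies
\begin{equation}\label{contract}
\|w*\nu-w*\nu_F\|_\infty\le\alpha',\qquad W(\nu,\nu_F)\le\tfrac23W(\nu).
\end{equation}
Moreover, if $\alpha$ is below a fixed constant, then for such $\nu$ and every $\alpha''$-admissible $\nu'$ with $\alpha''\le\alpha$,
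\begin{equation}\label{mass}
|\nu'|\le1+\alpha''+CW(\nu,\nu'),\qquad|\nu'|\le1+\alpha''+CW(\nu').
\end{equation}
\end{lemma}

\begin{proof}
Consider a weakly convergent sequence of such $\nu$ with $\alpha\to0$. The limit has $W=0$, so its support lies in a frame $F_0$ by Lemma \ref{generic}(3). Its mass is at least one and its atoms have mass at most $M^{-3}$. So it equals $\nu_{F_0}$, and $w*\nu\to w*\nu_{F_0}$ uniformly.

Split $\nu=\nu_{\rm in}+\nu_{\rm out}$, where $\nu_{\rm in}$ is the part within $c/4$ of $F_0$. There we write points as $p+u$ with $p\in F_0$, and $w$ of a difference of two points equals $|u-u'|^2$. Let $\bar u$ be the mean of $u$ under $\nu_{\rm in}$ and put $F=F_0+\bar u$. Then $\bar u\to0$, and
\[
W(\nu_{\rm in})=2|\nu_{\rm in}|\int|u-\bar u|^2d\nu_{\rm in}=2|\nu_{\rm in}|\,W(\nu_{\rm in},\nu_F).
\]
Both $w*\nu_{\rm in}$ and $w*\nu_F$ converge uniformly to $w*\nu_{F_0}$, which is bounded below on the support of $\nu_{\rm out}$. Therefore
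\[
W(\nu)\ge W(\nu_{\rm in})+2W(\nu_{\rm in},\nu_{\rm out})\ge(2-o(1))W(\nu,\nu_F).
\]
This proves \eqref{contract}.

The balls of radius $1/5$ around the points of $F$ have $\nu'$-mass at most $1+\alpha''$. Outside these balls $w*\nu\ge1/C$. This gives the first bound in \eqref{mass}. The second is trivial if $|\nu'|\le1$ or if $W(\nu')$ is not small. In the remaining case it follows from the first with $\nu=\nu'$.
\end{proof}

For a configuration $X$, a cube $Q$ and a point $x$, we define measures on $\mathbb T$ by
\begin{equation}\label{nus}
\nu_Q=\frac1{|Q|}\sum_{x_i\in Q}\delta_{x_i},\qquad\nu_{n,x}=\sum_iJ_n(x_i-x)\delta_{x_i},\qquad\sigma_{n,x}=\frac1{f_n}\sum_{k\ge n}\eta_k\nu_{k,x}.
\end{equation}
Let $\nu'_{n,x}$ be defined like $\nu_{n,x}$, with $\varphi_n$ in place of $J_n$. A ball of radius $1/5$ holds at most one particle. Hence $\nu_{n,x}$, $\nu'_{n,x}$ and $\sigma_{n,x}$ are $C/R_n$-admissible, and $\nu_Q$ is $C/\ell$-admissible if $Q$ has side $\ell\ge M$. The levels $k\ge n$ create the potential $f_n(w*\sigma_{n,y})(y)$ at the point $y$. For finitely many particles in $\R^3$, the energy of level $n$ is
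\begin{equation}\label{square}
\frac{\eta_n}2\int_{\R^3}W(\nu'_{n,y})\,dy .
\end{equation}

\section{Main Propositions}\label{props}

\subsection{Rigidity}
The first proposition says that a perfect crystal cannot become imperfect, and that it carries an orientation.

\begin{proposition}\label{rigprop}
There are $\delta_1\in(0,0.1)$ and $\varepsilon>0$ such that the following hold for all $L\in M\mathbb N$.
\begin{enumerate}
\item Let $X$ be allowed and $x\in\Z^3$. If $\Delta_y(X)\le\delta_1$ for all $y\in\Z^3$ with $|y-x|\le103$, then $\Delta_x(X)\le\delta_1/2$.
\item On $\mathcal P_N=\{X\in\mathcal A_N:\Delta_x(X)<\delta_1\text{ for all }x\in\Z^3\}$ there is a locally constant function $\mathfrak s$ with values $\pm1$ such that $\mathfrak s(\pi X)=\sgn(\pi)\,\mathfrak s(X)$ for all permutations $\pi$.
\end{enumerate}
\end{proposition}
The proof is given in Section \ref{rig}.

\subsection{Trial States}
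Let $H^{(n)}$ be the scalar operator in $\R^3$ that contains the kinetic energy, the hard core, the term $-\mu N$ and the levels $k\le n$. For a cube $Q$ of side $\ell\in M\mathbb N$, an \emph{$\ell$-state} is a mixed state $\omega$, of variable particle number, whose particles stay at distance at least $R_0+1$ from $\R^3\setminus Q$. We put
\[
e_n(\omega)=\ell^{-3}\omega(H^{(n)}),\qquad\tau(\omega)=\omega(\nu_Q),\qquad e_n^*(\ell)=\inf_\omega e_n(\omega).
\]

\begin{proposition}\label{trialprop}
For every $n\ge0$ there is an $\ell_n$-state $\omega_n$ with
\begin{equation}\label{T12}
e_n(\omega_n)\le-\mu+\beta A,\qquad W(\tau(\omega_n))\le\beta,
\end{equation}
and such that, if $n\ge n_0$,
\begin{equation}\label{T3}
e_n(\omega_n)\le e_n^*(\ell_n)+\beta f_{n+1}.
\end{equation}
\end{proposition}
The proof is given in Section \ref{trial}.

\subsection{Local Order}
A configuration is \emph{ordered at $x$} if there is a frame $F$ with two properties. Every particle in $B(x,2R_0)$ is within $\delta_2$ of $F$, and every point of $F\cap B(x,R_0/2)$ is within $\delta_2$ of a particle.

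\begin{proposition}\label{locprop}
Let $L\in M\mathbb N$ with $L\ge L_{n_0}$. Every ground component has $N\ge L^3/2$. For every weight $f$ on it and every $x\in\Lambda_L$,
\[
\mathbb P_f(X\text{ is ordered at }x)\ge\tfrac12 .
\]
\end{proposition}
The proof is given in Section \ref{loc}.

\section{Proof of the Main Theorem}\label{main}

\subsection{Absence of Defects}
Fix a ground component $\mathcal C$. In this section, sums over $x$ run through $\Z^3/L\Z^3$.

\begin{lemma}\label{exact}
Let $g_x$ be Lipschitz functions with $\sum_x|\nabla g_x|^2\le C_0\sum_xg_x^2$ almost everywhere on $\mathcal C$. Suppose that each $g_x$ vanishes on the configurations in $\mathcal C$ that are ordered at $x$. Then all $g_x$ vanish on $\mathcal C$.
\end{lemma}
\begin{proof}
Suppose not, and integrate the hypothesis against $\Psi_0^2$. Then some $g_x$ satisfies $\int|\nabla g_x|^2\Psi_0^2\le C_0\int g_x^2\Psi_0^2\ne0$. After normalization it is a weight that gives probability zero to order at $x$. This contradicts Proposition \ref{locprop}.
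\end{proof}

\begin{lemma}\label{group}
We have $\mathcal C\subset\mathcal P_N$, and every even permutation maps $\mathcal C$ to itself.
\end{lemma}
\begin{proof}
Take $g_x=\min\{1,(2\Delta_x/\delta_1-1)_+\}$. Order at $x$ implies $\Delta_x\le\delta_2$, hence $g_x=0$. We have $|\nabla g_x|\le2/\delta_1$, and $\nabla g_x=0$ almost everywhere on $\{\Delta_x\le\delta_1/2\}$. If $\Delta_x>\delta_1/2$, Proposition \ref{rigprop}(1) gives a lattice point $y$ with $|y-x|\le103$ and $g_y=1$. So Lemma \ref{exact} applies, and $\Delta_x\le\delta_1/2$ on $\mathcal C$ for all $x$.

Consider the $3$-cycles that map $\mathcal C$ to itself. If their supports form a connected hypergraph on $\{1,\dots,N\}$, they generate the alternating group. Suppose instead that some connected component $I$ is a proper subset. With $h(y)=\min\{1,(6-|y|)_+\}$, put
\[
g_x=\max_{i\in I}h(x_i-x)\cdot\max_{j\notin I}h(x_j-x).
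\]
Because $\mathcal C\subset\mathcal P_N$, every lattice point has a particle within distance $3$. Follow a nearest-neighbour lattice path from a particle in $I$ to a particle outside $I$. At some point $y$ of the path both kinds lie within distance $5$, so $g_y=1$. Thus the $g_x$ do not all vanish. Moreover, $g_x\ne0$ implies $g_y=1$ for some $|y-x|\le20$. Since $|\nabla g_x|\le2$, the gradient hypothesis of Lemma \ref{exact} holds.

Now let $X\in\mathcal C$ be ordered at $x$, and take a ring of its frame inside $B(x,25)$. Move its three particles onto their sites, then along the three legs, and then to each other's original positions. During this motion, every difference of length at most $R_0$ that changes stays within $2\delta_2<\varepsilon$ of $\Gamma$. The path is therefore allowed, and the corresponding $3$-cycle maps $\mathcal C$ to itself. Any two neighbouring sites lie in a common ring, so these cycles connect all particles in $B(x,6)$. Hence $g_x(X)=0$, which contradicts Lemma \ref{exact}.
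\end{proof}

\subsection{Proof of Theorem \ref{core}(1)}
The fermionic energy is at least $E$, because the operator acts on each spin component separately. Take a ground component $\mathcal C$. Extend $\Psi_0$ symmetrically to the images of $\mathcal C$ under permutations, and by zero elsewhere. By Lemma \ref{group} and Proposition \ref{rigprop}(2), for a unit vector $\uparrow\in\mathbb C^{\mathbf q}$ the function
\[
\mathfrak s(X)\,\Psi_0(X)\ \uparrow\otimes\cdots\otimes\uparrow
\]
is antisymmetric. It has energy $E$. So the fermionic ground state energy equals $E$.

Let $\Psi$ be any fermionic ground state. Each of its spin components is a scalar ground state or zero. So $\Psi$ is supported on ground components, $N\ge L^3/2$, and on each ground component $\Psi=\Psi_0\,u$ with a constant tensor $u$. The even permutations preserve this component and $\Psi_0$. By antisymmetry, $u$ is invariant under the alternating group. Such a tensor is the sum of a symmetric and an antisymmetric tensor. The latter vanishes once $N>\mathbf q$. Hence $\Psi$ is fully polarized.\qed

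\subsection{Proof of Theorem \ref{core}(2)}
This part is standard. Let $e_{\rm F}(\rho)=\frac35(3\pi^2)^{2/3}\rho^{5/3}$. Given $\alpha>0$, fix $n$ so large that the Slater ground state of $n$ free spin-$1/2$ fermions in a Dirichlet cube of side $\ell$ has energy at most $(1+\alpha)\ell^3e_{\rm F}(n/\ell^3)$. Multiply it by
\[
\prod_{i<j}\min\{1,(|x_i-x_j|-R_0-1)_+\}.
\]
After normalization, this changes the kinetic energy by $O_n(\ell^{-3})$. Fill the torus with copies of this state, separated by corridors of width $R_0+1$. The pair density is $O_n(\ell^{-6})$, so the tail contributes $O_n(\ell^{-6})$ per unit volume. Optimizing $\ell$ and letting $\alpha\to0$, we find that the ground state energy per volume is at most $(1-o(1))\min_\rho(e_{\rm F}(\rho)-\mu\rho)$, in the limit $L\to\infty$ followed by $\mu\to0$.

Since $v\ge0$, a ground state with spin densities $\rho_\uparrow,\rho_\downarrow$ has energy per volume at least
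\[
\sum_{\varsigma=\uparrow,\downarrow}\Big(\tfrac35(6\pi^2)^{\frac23}\rho_\varsigma^{\frac53}-\mu\rho_\varsigma\Big)-o_{L\to\infty}(1).
\]
Scaling and strict convexity force $\rho_\varsigma=(1+o(1))\mu^{3/2}/(6\pi^2)$ for both spins. We apply this to a ground state of highest weight, for which $2S=(\rho_\uparrow-\rho_\downarrow)L^3$.\qed

\section{Rigidity}\label{rig}

This section proves Proposition \ref{rigprop}.

\begin{lemma}\label{unique}
Suppose that two ideal configurations coincide on a ball of radius $r\ge25$. Then they have the same frame. In the concentric ball of radius $r-3$, they have the same active rings with the same parameters.
\end{lemma}
\begin{proof}
Active rings are sparse, so the two frames share three nearby points. They agree by Lemma \ref{generic}(3). A point $\gamma_a(s)$ with $0<s<1$ is not a site, and it determines $a$ and $s$. This follows from (G3) after subtracting a site at distance about $10$.
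\end{proof}

We call $X\subset\R^3$ \emph{exact} if every nonzero difference of its points that is shorter than $R_0$ lies in $\Gamma$.

\begin{lemma}\label{classify}
If $\delta_1$ is small, then every exact $X$ with $\Delta_y(X)\le\delta_1$ coincides with an ideal configuration on $B(y,50)$.
\end{lemma}

\begin{proof}
By compactness, it suffices to treat an exact $X$ that is sufficiently close, on $B(y,99)$, to one fixed ideal configuration $Y$. We may assume that $Y$ has frame $P$. A site in $B(y,95)$ is \emph{resting} if it belongs to no active ring of $Y$. Let $p+u_p$ be the particle near a resting site $p$.

\emph{Step 1: anchors.} Choose ten resting sites in $B(y,30)$ at mutual distance more than $5$, and call them anchors. For two anchors, Lemma \ref{generic}(2) gives $u_p-u_{p'}\in\mathcal D_p\cup(-\mathcal D_{p'})$. If this vector is not zero, its symbol is a multiple of $[\xi]-[q]$, where $q\in\{p,p'\}$ and $\xi$ is an apex next to $q$.

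Three anchors cannot have three distinct displacements. Indeed, their three differences sum to zero. By (G2), all three would then involve the same apex, and hence the same anchor, which is impossible. Likewise, two disjoint pairs of anchors cannot have the same nonzero difference. So at least nine anchors have the same displacement, and after translating $X$ it is zero. Comparing any resting site $p$ with two of these nine that share no ring with $p$, we obtain
\begin{equation}\label{uinD}
u_p\in\mathcal D_p .
\end{equation}

\emph{Step 2: $Y$ has an active ring in $B(y,95)$.} Let $T$ be such a ring, and let $x_a$ be the particle near $\gamma_a(s_T)$. Comparison with an undisplaced anchor and Lemma \ref{generic}(1) give $x_a=\gamma_a(s_a)$ for some $s_a$. For two legs of $T$, the same lemma gives $x_a-x_b=\gamma_a(s')-\gamma_b(s')$ for some $s'$. Hence
\[
\gamma_a(s_a)-\gamma_a(s')=\gamma_b(s_b)-\gamma_b(s').
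\]
Chords of a leg are almost parallel to its edge, and the edges of $T$ meet at angles of about $45^\circ$ or more. So both sides vanish, and $s_a=s_b$.

Next, compare $x_a$ with a resting particle $p+u_p$. By Lemma \ref{generic}(1), $u_p$ is a chord of $\gamma_a$. It is therefore a combination of the two segments of this leg, whose symbols do not involve $[p]$. Now \eqref{uinD} and (G2) give $u_p=0$. So $X$ is ideal on $B(y,50)$.

\emph{Step 3: $Y$ has no active ring in $B(y,95)$.} Then all sites in $B(y,92)$ are resting. If $u_p=0$ throughout $B(y,90)$, we are done. Otherwise let $u_p=\lambda(\xi_a-p)$ with $\lambda>0$. If $p'$ is another site of $T(a)$, the direction $\xi_a-p$ is not among those allowed at $p-p'$. So $u_{p'}\ne0$.

Let $p'\ne p$ be any displaced site in $B(y,92)$, with $u_{p'}=\lambda'(\xi_b-p')$. The symbol of $u_p-u_{p'}$ involves both $[p]$ and $[p']$. By (G2), this vector lies on a ray of the third kind in Lemma \ref{generic}(2). Hence $T(b)=T(a)$ and $\lambda'=\lambda$, and the two legs both start or both end at these sites. So exactly one ring is displaced, and its three particles have a common parameter. Again $X$ is ideal on $B(y,50)$.
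\end{proof}

\begin{proof}[Proof of Proposition \ref{rigprop}]
(1) Fix any sufficiently small $\delta_1$, and suppose that the claim fails along a sequence $\varepsilon\to0$. After centering at $x$, a subsequence of the counterexamples converges locally to an exact configuration $X$. It satisfies $\Delta_x(X)\ge\delta_1/2$, and $\Delta_y(X)\le\delta_1$ for all lattice points with $|y-x|\le103$. By Lemma \ref{classify}, it is ideal on each $B(y,50)$. By Lemma \ref{unique}, these descriptions have a common frame and agree on the active rings. Two rings at distance less than $20$ would both be seen in one of these balls. So $X$ coincides with a single ideal configuration on $B(x,102)$. This gives $\Delta_x(X)=0$, a contradiction.

(2) Draw an arrow from $p_z$ to $p_{z+e_1}$ whenever $z_1$ is even. This is an oriented perfect matching of $P$. It is $M\Z^3$-periodic, so every frame carries such a matching.

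Let $X\in\mathcal P_N$. A \emph{chart} is a pair $(x,Y)$, with $x\in\Z^3$ and $Y$ ideal, for which the supremum in \eqref{Delta} is less than $\delta_1$. We use it for the particles in $B(x,50)$. Two charts used for the same particle are close on the ball of radius $50$ around it. By Lemma \ref{unique} and compactness, for small $\delta_1$ they have the following properties near this particle. Their frames have the same sign and differ by a translation shorter than $10^{-2}$. A ring with parameter in $[\frac1{10},\frac9{10}]$ in one chart is also an active ring in the other, formed by the same particles.

For each triple of particles that forms such a ring, choose whether to assign all three to the starts or to the ends of their legs. Assign every other particle to its nearest site. In each chart this is a local bijection between particles and sites, and the charts are compatible. The matching of the sites therefore induces an oriented perfect matching of $\{1,\dots,N\}$. List its pairs in any order, and let $\mathfrak s(X)$ be the sign of the resulting permutation.

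The order of the pairs does not affect this sign. Neither does the choice made for a triple, since changing it acts by a $3$-cycle. So $\mathfrak s$ is well defined, and it can be computed from any family of charts that covers the torus. A chart for $X$ remains a chart for nearby configurations, so $\mathfrak s$ is locally constant. Relabelling the particles by $\pi$ multiplies $\mathfrak s$ by $\sgn\pi$.
\end{proof}

\section{Trial States}\label{trial}

This section proves Proposition \ref{trialprop}. For $n\ge n_0$ put $\zeta_n=2^{n_0-n-4}\beta\eta_{n+1}$. We show by induction that for all sufficiently large $\ell\in M\mathbb N$ there is an $\ell$-state $\omega$ with
\begin{equation}\label{induct}
e_n(\omega)\le e_n^*(\ell)+\zeta_n,\qquad W(\tau(\omega))\le\beta(1-2^{n_0-n-1}).
\end{equation}

\subsection{The Pinned Crystal}
Put one particle, in a wave packet of radius $\varrho<\varepsilon/2$, at each site of $P$ in $Q$ that is farther than $R_0+2$ from the boundary. This $\ell$-state has $W(\tau)\le C\varrho^2$. For every $n$,
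\[
e_n\le-\mu+C\mu/\ell+C\varrho^{-2}+CA\varrho^2 .
\]
Note that $\zeta_{n_0}\ge\beta\kappa A/64$. Take $\varrho=A^{-1/4}$. For large $A$ and $\ell$ we get
\begin{equation}\label{pinned}
e_n\le-\mu+\zeta_{n_0}/2,\qquad W(\tau)\le\beta/2 .
\end{equation}
We use this state as $\omega_n$ for all $n\le n_0$.

To start the induction we need a matching lower bound. For an allowed configuration in $Q$ and $k\le n_0$, the second inequality in \eqref{mass} gives
\[
N=\int|\nu'_{k,y}|\,dy\le(1+C/R_1)(\ell+R_{n_0})^3+C\int W(\nu'_{k,y})\,dy .
\]
Multiply by $\mu$ and average over $k\le n_0$ with weights proportional to $\eta_k$. We have $\sum_{k\le n_0}\eta_k\ge A/2$ and $\mu\le2mA$. So for small $m$, the last term is dominated by the energies \eqref{square} of these levels. Hence $e^*_{n_0}(\ell)\ge-\mu-\zeta_{n_0}/2$ for large $R_1$ and $\ell$. This proves \eqref{induct} for $n=n_0$.

\subsection{Adding a Level}
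Let $n>n_0$ and $\ell'=\ell_{n-1}$, and let $\omega_{n-1}$ be an $\ell'$-state satisfying \eqref{induct} at level $n-1$. Consider the mean-field problem
\[
\mathcal F=\inf\Big\{e_{n-1}(\omega)+\frac{\eta_n}2W(\tau(\omega)):\ \omega\text{ an $\ell'$-state}\Big\},
\]
which satisfies $-CA\le\mathcal F\le0$. Let $\omega'$ attain the infimum up to $\min\{\zeta_{n-1},\zeta_n/4\}$. Comparing $\omega'$ with $\omega_{n-1}$ gives
\begin{equation}\label{Wstep}
W(\tau(\omega'))\le W(\tau(\omega_{n-1}))+4\zeta_{n-1}/\eta_n\le\beta(1-2^{n_0-n-1}).
\end{equation}

\emph{Upper bound.} Tile space by the cubes $Q_j$ of a grid of side $\ell'$. Let $\omega$ be the product of translates of $\omega'$ in those $Q_j$ that lie in $Q$. Then $\tau(\omega)\le\tau(\omega')$, so \eqref{Wstep} holds for $\omega$. The levels below $n$ couple different cubes only through particles within $R_{n-1}$ of their faces. At level $n$, different cubes are independent and $J_n$ varies slowly. Thus
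\begin{equation}\label{upper}
e_n(\omega)\le\mathcal F+\frac{\zeta_n}4+CA\Big(\frac{R_{n-1}}{\ell'}+\frac{\ell'}{R_n}+\frac{\ell'}{\ell}\Big).
\end{equation}

\emph{Lower bound.} Localize an arbitrary $\ell$-state into the cubes $Q_j$, and discard the particles within $R_0+2$ of their faces. This costs $C\mu/\ell'$ per unit volume. Drop the couplings between different cubes at the levels below $n$. Put
\[
a_j(y)=\int_{Q_j}\varphi_n(x-y)\,dx,\qquad\tilde\nu_y=\sum_ja_j(y)\nu_{Q_j}.
\]
Then $\sum_ja_j(y)=1$ and $\int a_j(y)\,dy=\ell'^3$. The measures $\tilde\nu_y$ and $\nu'_{n,y}$ differ by $C\ell'/R_n$ in total variation. By \eqref{square}, up to this error the remaining operator is $\int\mathcal K_y\,dy$, where
\[
\mathcal K_y=\ell'^{-3}\sum_ja_j(y)H^{(n-1)}_{Q_j}+\frac{\eta_n}2W(\tilde\nu_y),
\]
and $H^{(n-1)}_{Q_j}$ acts on the particles in $Q_j$. We claim that
\begin{equation}\label{Ky}
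\mathcal K_y\ge\mathcal F-o(1)\qquad\text{as }R_n\to\infty,
\end{equation}
uniformly in $y$ and $\ell$.

Fix $\alpha>0$ and approximate $w$ uniformly by a trigonometric polynomial. Up to an error $\alpha$, the number $W(\tilde\nu_y)$ is then a continuous function of finitely many Fourier coefficients of $\tilde\nu_y$. Apply a smooth quadratic partition of unity in these coefficients, with supports so small that this function varies by at most $\alpha$ on the convex hull of each. The IMS error for $\mathcal K_y$ is at most $C_\alpha\max_ja_j^2$, which tends to zero.

For each localized state, translate its marginals in the cubes $Q_j$ to one cube, and mix them with the weights $a_j$. The result is an $\ell'$-state $\bar\omega$, and $\tau(\bar\omega)$ is the expectation of $\tilde\nu_y$. The expectation of $\mathcal K_y$ is therefore at least
\[
e_{n-1}(\bar\omega)+\frac{\eta_n}2\big(W(\tau(\bar\omega))-3\alpha\big)\ge\mathcal F-2\eta_n\alpha .
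\]
This proves \eqref{Ky}.

Only the points $y$ within $2R_n$ of $Q$ contribute to the integral. So
\[
e_n^*(\ell)\ge\mathcal F-C\mu/\ell'-o_{R_n\to\infty}(1)-CAR_n/\ell .
\]
Choose $\ell'$, then $R_n$, then $\ell$ large. Together with \eqref{upper}, this gives \eqref{induct} at level $n$.

Finally, \eqref{induct} contains \eqref{T3} and the second bound in \eqref{T12}. The first bound in \eqref{T12} follows by comparing $e_n^*$ with \eqref{pinned}.\qed

\section{Local Order}\label{loc}

This section proves Proposition \ref{locprop}. Fix a ground component, a weight $f$ and a point $x$. We abbreviate $\sigma_k=\sigma_{k,x}$ and $\nu_k=\nu_{k,x}$, so that
\begin{equation}\label{recursion}
\sigma_k=\kappa\nu_k+(1-\kappa)\sigma_{k+1}.
\end{equation}
All these measures are $\beta$-admissible. We call such a measure $\sigma$ \emph{good} if
\[
W(\sigma)\le\delta,\qquad|\sigma|\ge1-\sqrt\delta .
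\]
Lemma \ref{measures} applies to good measures. The functions $|\nu_k|$, $W(\sigma_{k+1},\nu_k)$ and $W(\sigma_{k+1},\nu_F)$ have gradient at most $C$ on allowed configurations, uniformly in $k$ and $L$.

\subsection{The Scale of the Box}
Let $n\ge n_0$ be such that $L_n\le L<L_{n+1}$. For $k\ge n+2$ we have $R_k\ge L/\beta$, so the periodization of $J_k$ equals $L^{-3}(1+O(\beta))$. These levels therefore contribute $\frac12f_{n+2}L^3(W(\nu_{\Lambda_L})+O(\beta))$ to the energy. Moreover, $\sigma_{n+2}$ and $\nu_{\Lambda_L}$ differ by $C\beta$ in total variation.

Localize the rest of $H$ into cubes of side $\ell_n$, and drop level $n+1$. For an upper bound on $E$, tile the torus with copies of $\omega_n$. The boundary errors per unit volume are at most $CA(R_n/\ell_n+\ell_n/L)\le\beta f_{n+2}$. Level $n+1$ costs at most $C\eta_{n+1}\le C\kappa f_{n+2}$. We obtain
\begin{align*}
H&\ge L^3\Big(e_n^*(\ell_n)+\tfrac12f_{n+2}\big(W(\nu_{\Lambda_L})-C\beta\big)\Big),\\
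E&\le L^3\Big(e_n(\omega_n)+Cf_{n+2}(\kappa+\beta)\Big).
\end{align*}
Since $E\ge-\mu N$, the second line and \eqref{T12} give $N/L^3\ge1-C(\kappa+\beta)/m$. In particular $N\ge L^3/2$. By \eqref{T3},
\[
H-E\ge\tfrac12f_{n+2}L^3\big(W(\nu_{\Lambda_L})-C\kappa-C\beta\big).
\]
Because $L_n$ is large, Lemma \ref{prob} yields
\begin{equation}\label{LRO}
\mathbb P_f\big(W(\nu_{\Lambda_L})\le\delta/2\big)\ge0.95 .
\end{equation}
On this event $\sigma_{n+2}$ is good.

\subsection{Descending One Scale}

\begin{lemma}\label{descend}
For $1\le k\le n+1$,
\[
\mathbb P_f(\sigma_{k+1}\text{ is good and }\sigma_k\text{ is not good})\le2^{-k}/20 .
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_{k-1}$, $\sigma=\sigma_{k+1}$ and $\nu=\nu_k$. Note that $\ell\le\beta L$. By \eqref{T12}, the measure $\tau(\omega_{k-1})$ has mass at least $1-\beta/m$, so Lemma \ref{measures} applies to it. Given any frame $F$, we can therefore move $\omega_{k-1}$ by a map $y\mapsto\theta\pm y$ so that its periodized density $\tau$ satisfies
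\begin{equation}\label{tauF}
W(\sigma,\tau)\le W(\sigma,\nu_F)+\delta/50 .
\end{equation}
We may further translate it by $M\Z^3$. Let $Q$ be one of the resulting cubes, with centre $y_Q$ in $B(x,R_k)$.

Take any state. Localize its particles into those outside $Q$, those well inside $Q$, and those in a boundary layer, which we discard. The inner particles form an $\ell$-state. Their energy for $H^{(k-1)}$ is at least $\ell^3\underline e$, where we may take either $\underline e=e^*_{k-1}(\ell)$ or the expectation of $\underline e=-\mu|\nu_Q|$. We drop all their other interactions at the levels up to $k$.

Now replace the inner particles by the moved copy of $\omega_{k-1}$. The new state obeys the hard core, so its energy is at least $E$. We compare the two energies.
\begin{itemize}
\item Localizing and discarding cost at most $C\mu\ell^2$. The levels below $k$ couple the new particles to the outer ones by at most $CAR_{k-1}\ell^2$. Both are below $\beta f_{k+1}\ell^3$, by the choice of $\ell_{k-1}$.
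\item Level $k$ gives the new particles an energy of at most $C\kappa f_{k+1}\ell^3$.
\item Throughout $Q$, the levels above $k$ create the potential $f_{k+1}(w*\sigma+O(\beta))$. Indeed, moving the base point of $\sigma$ changes it by $CR_k/R_{k+1}$, and the particles in or next to $Q$, old or new, contribute at most $C\ell^3(R_{k+1}^{-3}+L^{-3})$ to it.
\end{itemize}
Hence, as quadratic forms,
\[
\ell^{-3}(H-E)\ge f_{k+1}\big(W(\sigma,\nu_Q)-W(\sigma,\tau)-C\kappa-C\beta\big)+\underline e-e_{k-1}(\omega_{k-1}).
\]

Average this inequality over $Q$, with weights proportional to $J_k(y_Q-x)$. The average of $\nu_Q$ differs from $\nu$ by $C\ell/R_k$ in total variation, which is negligible by the choice of $R_k$. Put
\[
G_F=f_{k+1}\big(W(\sigma,\nu)-W(\sigma,\nu_F)-\delta/20\big).
\]
Using \eqref{tauF}, \eqref{T12} and \eqref{T3}, we obtain
\begin{align}
H-E&\ge\ell^3\big(G_F+\mu(1-|\nu|)-\beta A\big)&&\text{for all }k,\label{G1}\\
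H-E&\ge\ell^3G_F&&\text{for }k>n_0 .\label{G2}
\end{align}

Apply Lemma \ref{prob} to these bounds, for $F$ in a finite net of frames whose mesh depends only on $\delta$. The gradients are at most $CA$, and $\ell$ is as large as we wish. So, outside an event of probability $2^{-k}/20$, the right side of \eqref{G1} is at most $\ell^3f_{k+1}\delta/20$ for \emph{all} frames, and the same holds for \eqref{G2} if $k>n_0$.

Assume that this is the case and that $\sigma$ is good. By \eqref{contract}, we can choose $F$ with $W(\sigma,\nu_F)\le2\delta/3$. Then \eqref{G1} gives
\begin{equation}\label{both}
f_{k+1}W(\sigma,\nu)+\mu(1-|\nu|)\le0.77\,\delta f_{k+1}+\beta A .
\end{equation}
It follows that $1-|\nu|\le\delta/m\le\sqrt\delta$.

Next we show that $W(\sigma,\nu)\le0.8\,\delta$. For $k>n_0$ this comes directly from \eqref{G2}. For $k\le n_0$ we have $f_{k+1}\ge A/4$, and \eqref{mass} gives $|\nu|\le1+\beta+CW(\sigma,\nu)$. So \eqref{both} implies $(1-Cm)W(\sigma,\nu)\le0.77\,\delta+C\beta$, which suffices.

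By \eqref{recursion}, we conclude that $|\sigma_k|\ge1-\sqrt\delta$ and
\[
W(\sigma_k)\le(1-\kappa)^2\delta+1.6\,\kappa\delta+C\kappa^2\le\delta,
\]
because $\kappa$ is small compared with $\delta$. Thus $\sigma_k$ is good.
\end{proof}

Combining \eqref{LRO} with Lemma \ref{descend}, we see that $\sigma_1$ is good with probability at least $0.9$.

\subsection{The Unit Scale}
Let $U(y)=\sum_jv_{\rm t}(y-x_j)$. On $B(x,2R_0)$ we have $U=A(w*\sigma_1+O(\beta))$. Let $2c_1>0$ be the minimum of $w*\nu_F$ at distance at least $\delta_2$ from $F$. It does not depend on $F$.

Suppose that $\sigma_1$ is good, and take $F$ as in \eqref{contract}. For $p\in F$ we have $(w*\sigma_1)(p)\le M^3W(\sigma_1,\nu_F)\le C\delta$. So for $y\in B(x,2R_0)$,
\begin{equation}\label{U}
U(y)\ge c_1A\ \text{ if }\dist(y,F)\ge\delta_2,\qquad U(y)\le\mu/4\ \text{ if }\dist(y,F)\le\delta .
\end{equation}

\emph{Misplaced particles.} Localize and remove all particles in $B(x,2R_0)$, together with some in a unit layer around this ball. The remaining state has energy at least $E$, so
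\[
H-E\ge\frac12\sum_{x_i\in B(x,2R_0)}U(x_i)-C\mu .
\]
By \eqref{dirichlet} and Markov's inequality, the probability that some particle in this ball has $U(x_i)\ge c_1A$ is at most $(C\mu+2C_0)/(c_1A)\le Cm$. This is below $0.1$.

\emph{Vacancies.} Let $y$ belong to a $\delta$-net of $B(x,R_0)$ with at most $C\delta^{-3}$ points. Let $O_y$ be the event that $U(y)\le\mu/4$ and $\dist(y-x_j,K)\ge4\delta$ for all $j$. Choose a Lipschitz function $0\le g\le1$ that equals $1$ on $O_y$, and vanishes unless $U(y)\le\mu/3$ and all these distances are at least $2\delta$. We can arrange $|\nabla g|\le C/\delta$.

Add to the state $gf\Psi_0$ one particle, in a wave packet supported in $B(y,\delta)$. The hard core is respected. The energy changes by at most
\[
C\delta^{-2}+\mu/3+CA\delta-\mu\le-\mu/2
\]
times the squared norm. Since the new state has energy at least $E$, \eqref{cut} gives
\[
\frac\mu2\,\mathbb P_f(O_y)\le\langle gf\Psi_0,(H-E)gf\Psi_0\rangle\le C\delta^{-2}.
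\]
For large $A$, the union of the events $O_y$ has probability below $0.1$.

With probability at least $0.7$, therefore, $\sigma_1$ is good and neither of the two exceptional events occurs. By \eqref{U}, all particles in $B(x,2R_0)$ are then within $\delta_2$ of $F$. Suppose that a point $p\in F\cap B(x,R_0/2)$ had no particle within $\delta_2$, and take a net point $y$ with $|y-p|\le\delta$. Every difference $y-x_j$ of length at most $R_0+1$ would be within $\delta+\delta_2$ of $\Gamma$. Together with \eqref{U}, this would imply $O_y$, which we have excluded. Hence the configuration is ordered at $x$. This proves Proposition \ref{locprop}.\qed

\end{document}
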